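\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}{\mathbb{C}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Unique factorisation and the Gekhtman--Shapiro--Vainshtein conjecture}
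\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We decide, for every simply connected simple complex group and every
Belavin--Drinfeld triple, whether the coordinate ring has the cluster
structure conjectured by Gekhtman, Shapiro and Vainshtein. It does exactly
when the triple is aperiodic, and the same holds for pairs of triples. The
cluster variables are found as prime elements, and the exchange relations are
then forced by the Poisson bracket. For periodic triples satisfying an
orientation condition, which is automatic outside types $A$ and $D_{2n+1}$, we
obtain regular log-canonical coordinates with generalised exchange relations.
\end{abstract}

\section*{Introduction}

In \cite{gsv1}, Gekhtman, Shapiro and Vainshtein proposed that the
Belavin--Drinfeld classification of Poisson--Lie structures on a simple group
$G$ is reflected in cluster theory. A Belavin--Drinfeld triple $\gamma$
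determines a family of Poisson brackets on $\co(G)$ and a torus
$H_\gamma\subseteq G$. Put $\ch=H_\gamma\times H_\gamma$, acting on $G$ by left
and right translation. The conjecture asks for a cluster structure of geometric
type such that
\begin{itemize}
\item[(i)] the extended exchange matrix has full rank, and there are $\dim\ch$
frozen variables;
\item[(ii)] the cluster variables are regular, and the upper cluster algebra,
with frozen variables not inverted, is $\co(G)$;
\item[(iii)] the global toric action is generated by $\ch$;
\item[(iv)] every bracket in the family is compatible with the cluster
structure.
\end{itemize}
A fifth assertion, excluding other compatible Poisson--Lie brackets, follows
from these by \cite[Theorem 4.1]{gsv1}. Compatibility means that every extended
cluster is log-canonical and, as for the compatible pairs of \cite{bz}, that no
exchange ratio is a Casimir; see Remark~\ref{connected} on the second
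condition. The same question arises for the Poisson homogeneous brackets
attached to a pair of triples \cite{gsv3}.

For the trivial triple the conjecture was proved in \cite{gsv1}, building on
\cite{bfz}. To our knowledge, all other cases proved so far are of type $A$.
They include $SL_n$ for $n\leq5$ \cite{gsv1,e}, the Cremmer--Gervais triples
\cite{gsv2}, and the pairs satisfying a combinatorial condition called
aperiodicity \cite{gsv3,gsv5}. A periodic example on $GL_6$ was found to carry a
generalised cluster structure \cite{gsv4}, and such structures are allowed in
an amended form of the conjecture. Open torus orbits of symplectic leaves for
aperiodic data on rectangular matrices are studied in the recent paper
\cite{lv}.

Our aim is to settle the original conjecture for each triple in each Lie type.
We prove that a structure satisfying (i)--(iv) exists if and only if the pair of
triples is aperiodic (Theorem~\ref{main}).

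The plan comes from the work of Launois, Lenagan and Rigal on quantum unique
factorisation domains \cite{llr}. They use Cauchon's change of variables
\cite{c} to delete the derivation terms of an algebra in a localisation, invert
finitely many eigenvectors of a torus, and return to the algebra by means of
its invariant height one primes and Nagata's lemma. We delete the
non-standard terms of the bracket on an open subset of $G$, and return to
$\co(G)$ through the finitely many height one primes that have been lost. Here
unique factorisation is known in advance, and it provides the cluster
variables. Neither these variables nor the quiver need to be computed.

Several other ideas are borrowed. Goodearl and Yakimov \cite{gy} built clusters
from prime elements in iterated Poisson polynomial extensions. Mutations are
interpreted as blow-ups in \cite{ghk}, and cluster variables as equations of the
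boundary of a torus in \cite{gls}. The map $\Psi$ of Section~\ref{deleting} is a
form of the Poisson map that was constructed for all $G$ in \cite{gsv5} and
inverted there for aperiodic data of type $A$. We give a short independent proof
of the properties that we need. The obstruction in the periodic case rests on
the observation of \cite{mnty} that cluster varieties have an open torus orbit
of leaves.

The last section concerns the amended conjecture, on which our result is
partial. For orientable pairs we construct log-canonical coordinates consisting
of prime elements, together with generalised exchange relations, but we prove
completeness only after inverting the invariant Poisson primes.

All varieties are complex, and $G$ is simple and simply connected.

\section{Height one primes in Poisson unique factorisation domains}

This section shows that a single log-canonical torus in a factorial Poisson
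variety determines a system of exchange relations.

\begin{hypothesis}\label{hyp}
Let $A$ be a finitely generated Poisson algebra which is a unique factorisation
domain with $A^\times=\mc^*$, and let $\ch$ be a torus acting rationally on $A$
by Poisson automorphisms. Assume that ${\rm Spec}\,A$ has a {\em chart}: an
$\ch$-stable open subset isomorphic to $(\mc^*)^N$, whose coordinates $u_i$ are
$\ch$-eigenvectors with $\{u_i,u_j\}\in\mathbb{Q}u_iu_j$.
\end{hypothesis}

\begin{lemma}\label{nagata}
Let $Y$ be a nonempty affine open subset of ${\rm Spec}\,A$. The components of
its complement are defined by prime elements, which form a basis of
$\co(Y)^\times/\mc^*$. In particular, the coordinate ring $L$ of the chart
satisfies
\[
L=A[x_1^{-1},\dots,x_N^{-1}]=\mc[x_1^{\pm1},\dots,x_N^{\pm1}]
\]
for pairwise non-associate primes $x_i\in A$, which are log-canonical
$\ch$-eigenvectors.
\end{lemma}

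\begin{proof}
The complement of an affine open set has pure codimension one. Hence $\co(Y)$
is obtained by inverting finitely many primes, and unique factorisation
describes its units. For the chart, the $u_i$ form another basis of
$L^\times/\mc^*$.
\end{proof}

Write $\{x^a,x^b\}=\omega(a,b)x^{a+b}$ for $a,b\in\Lambda=\mathbb{Z}^N$, and let
$e_1,\dots,e_N$ be the standard basis. A derivation is {\em toric} if every
$x_i$ is an eigenvector for it. Let $K$ be the field of $\ch$-invariant Casimirs
in ${\rm Frac}\,A$, and let $\Lambda_0=\{a\mid x^a\in K\}$. This is a direct
summand of $\Lambda$. Since $\omega$ is rational, $\Lie\ch$ and the derivations
$x_i^{-1}\{x_i,-\}$ span the space of toric derivations that kill $x^a$ for all
$a\in\Lambda_0$. Consequently $K={\rm Frac}\,\mc[\Lambda_0]$, and $KL$ is a
Laurent polynomial ring over $K$ in $n=N-{\rm rank}\,\Lambda_0$ variables.

Let $\theta$ be the exterior product of a basis of this space of derivations.
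Up to a nonzero scalar, $\theta$ is the product of the highest nonzero exterior
power of the Poisson bivector with some elements of $\Lie\ch$. Therefore
\begin{equation}\label{theta}
\theta(A,\dots,A)\subseteq A,
\end{equation}
and the same holds for each localisation of $A$.

Call $k$ {\em frozen} if $x_kA$ is a Poisson ideal, and {\em mutable} otherwise.
Let $v_k$ be the valuation of the ring $\co_k=A_{(x_k)}$. If $f\in K^*$ has
$v_k(f)\neq0$, then $\{f,A\}=0$ forces $\{x_k,A\}\subseteq x_kA$. Thus $v_k$ is
trivial on $K$ when $k$ is mutable. Let $E_k$ be the ring generated by $K$ and
the $x_i^{\pm1}$ with $i\neq k$.

\begin{proposition}\label{key}
Assume Hypothesis~\ref{hyp}, and suppose that $v_k$ is trivial on $K$.

{\rm (a)} If $k$ is frozen, then $v_k$ is the $x_k$-adic valuation of
$E_k[x_k]$.

{\rm (b)} If $k$ is mutable, there is an $\ch$-invariant monomial
$y_k=x^{b_k}$, not involving $x_k$, such that
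\begin{equation}\label{compatible}
\omega(b_k,e_i)=0\quad(i\neq k),\qquad d_k:=\omega(b_k,e_k)>0.
\end{equation}
There is also an irreducible $F_k\in K[t]$, with $F_k(0)\neq0$, such that
$x_k\co_k\cap E_k=F_k(y_k)E_k$. On setting $x_k'=F_k(y_k)/x_k$, we have
\[
KL\cap\co_k=KL\cap E_k[(x_k')^{\pm1}].
\]
\end{proposition}

\begin{proof}
Put $x=x_k$ and $E=E_k$. Then $E\subseteq\co_k$ is a Laurent polynomial ring
over $K$ in $n-1$ monomials. Let $\fp=x\co_k\cap E$, a prime of height $d$, say.
If $d=0$, then $v_k$ is the $x$-adic valuation of $E[x]$. The toric derivation
$x^{-1}\{x,-\}$ then preserves $\co_k$, so $k$ is frozen. It is therefore enough
to show that, when $d\geq1$, the index $k$ is mutable and the conclusions of (b)
hold.

Choose regular parameters $f_1,\dots,f_d$ of $E_\fp$, and let $\mathbf{g}$ be a
tuple lifting a transcendence basis of its residue field $\kappa$ over $K$. In
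characteristic zero, the Jacobian of $(f_1,\dots,f_d,\mathbf{g})$ is a unit of
$E_\fp$. Hence
\[
\theta(x,f_1/x,\dots,f_d/x,\mathbf{g})\in x^{1-d}E_\fp^\times .
\]
All the arguments lie in $\co_k$, so (\ref{theta}) gives $d=1$. Write $\fp=FE$
and $x'=F/x$. We have also shown that $\theta(x,x',\mathbf{g})$ is a unit of
$\co_k$.

We claim that the residue of $x'$ is transcendental over $\kappa$. Otherwise,
lift its minimal polynomial to $P\in E_\fp[t]$. Then $P(x')/x\in\co_k$, and
$P'(x')$ is a unit. As $\theta(x,E_\fp,\mathbf{g})\subseteq xE_\fp$, we obtain
\[
x\,\theta(x,P(x')/x,\mathbf{g})=\theta(x,P(x'),\mathbf{g})
\equiv P'(x')\,\theta(x,x',\mathbf{g})\not\equiv0\pmod{x\co_k}.
\]
This contradicts (\ref{theta}), and the claim follows.

If $a=F^ru$ with $u\in E\setminus\fp$, then $ax^j=u(x')^rx^{r+j}$. By the claim,
\[
v_k\Big(\sum_ja_jx^j\Big)=\min_j\,({\rm ord}_F(a_j)+j)\qquad(a_j\in E).
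\]
Such a sum lies in $\co_k$ exactly when $F^{-j}$ divides $a_j$ for all $j<0$.
This is also the condition for it to lie in $E[(x')^{\pm1}]$.

It remains to find $F$. The elements of $\Lie\ch$, and the derivations
$x_i^{-1}\{x_i,-\}$ with $i\neq k$, preserve $\co_k$, $x\co_k$ and $E$. If $D$
is one of them, then $DF\in FE$, and a comparison of Newton polytopes gives
$DF\in KF$. Thus the exponents of the monomials of $F$ differ by elements of
\[
\Lambda_k=\{a\in\Lambda\mid a_k=0,\ x^a\text{ is $\ch$-invariant},\
\omega(a,e_i)=0\text{ for }i\neq k\}.
\]
The map $\omega(-,e_k)$ embeds $\Lambda_k/\Lambda_0$ in $\mathbb{Q}$, and this
group is nonzero because $F$ is not a unit. Choose $b_k$ representing its
positive generator. Up to a unit of $E$, we have $F=F_k(y_k)$ with $F_k$ as
stated. Finally, $\{x,x'\}=-d_ky_kF_k'(y_k)$ is a unit of $\co_k$, so $k$ is
mutable.
\end{proof}

Let $\mathcal{S}$ be the multiplicative set generated by the prime elements of
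$A$ that generate $\ch$-stable Poisson ideals.

\begin{theorem}\label{general}
Assume Hypothesis~\ref{hyp}. For each mutable $k$, replacing $x_k$ by $x_k'$
gives another log-canonical system, and
\[
A[\mathcal{S}^{-1}]=KL\cap\bigcap_{k\ \rm mutable}E_k[(x_k')^{\pm1}].
\]
\end{theorem}

\begin{proof}
The first statement follows from (\ref{compatible}). By the Newton polytope
argument above, a prime of $L$ generates an $\ch$-stable Poisson ideal exactly
when it is associate to an element of $\mc[\Lambda_0]$. Hence
$L[\mathcal{S}^{-1}]=KL$. Unique factorisation shows that $A[\mathcal{S}^{-1}]$
is the intersection of this ring with the $\co_k$ for $k$ mutable. Now apply
Proposition~\ref{key}.
\end{proof}

Recall that the Lie algebra of the global toric action of a cluster structure
consists of the toric derivations that kill all the exchange ratios $y_k$.

\begin{theorem}\label{cluster}
Assume Hypothesis~\ref{hyp}, and suppose that $K=\mc$. After the $x_i$ are
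rescaled, they form a seed whose extended exchange matrix has columns $b_k$.
This matrix has full rank, the cluster structure is compatible with the bracket,
and its upper cluster algebra, with frozen variables not inverted, is $A$.
\end{theorem}

\begin{proof}
By (\ref{compatible}), the $b_k$ are linearly independent, and
\begin{equation}\label{skew}
d_k(b_l)_k=\omega(b_k,b_l)=-d_l(b_k)_l
\end{equation}
for mutable $k,l$. So the matrix is skew-symmetrisable and of full rank. Each
$F_k$ is linear, and the independence of the $b_k$ allows us to rescale so that
$F_k=1+t$ for all $k$. Then $x_k'$ is the usual mutated variable, up to a
monomial in the other variables. Condition (\ref{compatible}) is the
compatibility criterion of \cite{gsv0,bz}.

For a seed of full rank, the upper cluster algebra with frozen variables
inverted is the intersection of the Laurent rings of that seed and its
neighbours \cite[Corollary 1.9]{bfz}. By Theorem~\ref{general}, it is the
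localisation of $A$ at the frozen variables. Inside this ring, $A$ is defined by
$v_i\geq0$ for $i$ frozen. By Proposition~\ref{key}(a), $v_i$ is the $x_i$-adic
valuation in the initial seed. This property is preserved by mutation, because
no exchange binomial is divisible by $x_i$. The result follows.
\end{proof}

\section{Deleting the Belavin--Drinfeld terms}\label{deleting}

Let $B_\pm=HU_\pm$ be opposite Borel subgroups of $G$, and let $\pi_\pm,\pi_0$
be the projections for $\fg=\fn_+\oplus\fn_-\oplus\fh$. Fix a nondegenerate
invariant form which is rational on the roots, and identify $\fh$ with $\fh^*$.
Let $\Pi$ be the set of simple roots and $\ell=|\Pi|$. Choose root vectors with
$(e_\alpha,e_{-\alpha})=1$. Put $\nu^*=-w_0\nu$, and denote representatives of
Weyl group elements by dots. For $I\subseteq\Pi$, let $\fs_I$ be the
corresponding semisimple subalgebra and $P_I\supseteq B_-$ the corresponding
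parabolic subgroup. The {\em support} of $u\in U_\pm$ is the least $I$ with
$\log u\in\fs_I$.

A {\em Belavin--Drinfeld triple} is an isometry $\gamma:\Gamma_1\to\Gamma_2$
between subsets of $\Pi$ that has no periodic points. We also write $\gamma$ for
the isomorphism $\fs_{\Gamma_1}\to\fs_{\Gamma_2}$ with
$e_{\pm\alpha}\mapsto e_{\pm\gamma\alpha}$ for $\alpha\in\Gamma_1$, and for the
nilpotent endomorphisms of $\fn_+$ and $U_+$ obtained by sending the other simple
root vectors to zero. The adjoint endomorphism $\gamma^*$ of $\fn_-$ is induced
in the same way by $\gamma^{-1}$. Let $H_\gamma$ be the subtorus of $H$ whose
Lie algebra is
\[
\fh_\gamma=\{x\in\fh\mid(\alpha-\gamma\alpha,x)=0\text{ for all }
\alpha\in\Gamma_1\}.
\]
The $r$-matrices of \cite{bd} are, in operator form,
\[
R=(1-\gamma)^{-1}\pi_++R_0\pi_0-\gamma^*(1-\gamma^*)^{-1}\pi_-,
\]
where $R_0\in{\rm End}\,\fh$ satisfies
\begin{equation}\label{cartan}
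R_0+R_0^*=1,\qquad R_0(\alpha-\gamma\alpha)=\alpha\quad(\alpha\in\Gamma_1).
\end{equation}
The solutions of (\ref{cartan}) form an affine space over
$\bigwedge^2\fh_\gamma$, which has rational points. By the Yang--Baxter
equation, $\fl=\{(R\xi,R\xi-\xi)\mid\xi\in\fg\}$ is a subalgebra of
$\fg\oplus\fg$. It is isotropic for the difference of the two forms. It contains
$(w,\gamma w)$ for $w\in\fn_+$, and each $(l_1,l_2)\in\fl$ satisfies
$\gamma\pi_+l_1=\pi_+l_2$.

Take a second triple $\gamma'$, with operator $R'$, and put
$\delta=(\gamma')^{-1}$; on $\fn_-$ and $U_-$ this means $(\gamma')^*$. For a
function $f$ on $G$, let $(\nabla f,x)$ and $(\nabla'f,x)$ be its derivatives
along $e^{tx}g$ and $ge^{tx}$. The bracket to be studied is
\begin{equation}\label{bracket}
\{f_1,f_2\}=(R\nabla f_1,\nabla f_2)-(R'\nabla'f_1,\nabla'f_2).
\end{equation}
It is invariant under $\ch=H_\gamma\times H_{\gamma'}$, and $R=R'$ gives the
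Poisson--Lie case. Changing $R_0$ and $R_0'$ adds a bivector from
$\bigwedge^2\Lie\ch$. This affects neither $K$, nor (\ref{compatible}), nor the
log-canonicity of a system of $\ch$-eigenvectors. We therefore take $R_0$ and
$R_0'$ to be rational.

Let $\{-,-\}_{\rm st}$ be the bracket obtained on replacing $R,R'$ by
$S=\pi_++R_0\pi_0$ and $S'=\pi_++R_0'\pi_0$. We use the following known facts.
\begin{itemize}
\item $\co(G)$ is a unique factorisation domain whose units are scalars
\cite{p}.
\item Each double Bruhat cell $G^{u,v}=B_+uB_+\cap B_-vB_-$ is a Poisson
subvariety for $\{-,-\}_{\rm st}$, and is a single $H\times H$-orbit of
symplectic leaves \cite{hl,kz}.
\item Each $G^{u,v}$ has a chart for this bracket and the torus $H\times H$
\cite{fz,kz}.
\end{itemize}
The references treat $R_0=R_0'=1/2$. Other choices add a rational bivector from
$\bigwedge^2(\fh\oplus\fh)$, which does not alter these statements.

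For $g\in B_+w_0B_+$, define $n,m\in U_+$ by
\[
g\in n\dot w_0B_+,\qquad m=\cdots\gamma^2(n)\gamma(n)n.
\]
The product is finite, and $m$ is the unique solution of $\gamma(m)^{-1}m=n$.
Put $\bar m=\gamma(m)$. For $x\in\fg$, let $\partial_x$ be differentiation along
$e^{tx}g$, and set $z(x)=\bar m^{-1}\partial_x\bar m\in\fn_+$.

\begin{lemma}\label{oneside}
For $i=1,2$, let $\xi_i\in\fg$, put $\eta_i=\Ad_{\bar m}^{-1}\xi_i$, and define
$a_i\in\fg$ by $(a_i,x)=(\eta_i,z(x))$ for all $x$. Then $a_i\in\Ad_g\fn_+$ and
\[
(S(\eta_1+a_1),\eta_2+a_2)-(a_1,\eta_2)=(R\xi_1,\xi_2).
\]
\end{lemma}

\begin{proof}
The map $z$ vanishes on $\Ad_g\fb_+$, so $a_i\in\Ad_g\fn_+=\Ad_n\fn_-$. Omit the
subscript from $\xi_1,\eta_1,a_1$, and put
\[
u=S(\eta+a)\in\fb_+,\qquad q=\Ad_{\bar m}a\in\Ad_m\fn_-,\qquad
y=\Ad_{\bar m}(u+z(u))-q.
\]
The left side of the required identity is $(y,\xi_2)$. We must show that
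$\epsilon=y-R\xi$ is zero.

We first check that
\begin{equation}\label{orth}
(y,p)=(y-\xi,\tilde p)
\end{equation}
for two families of elements $(p,\tilde p)\in\fl$. Let $w\in\fn_+$. The
variation $wm$ of $m$ is produced by $x=\Ad_{\bar m}^{-1}(w-\gamma w)$, and
$z(x)=\Ad_{\bar m}^{-1}\gamma w$. The definition of $a$ gives
$(q,w-\gamma w)=(\xi,\gamma w)$. Since $y+q\in\fb_+$, this is (\ref{orth}) for
$(w,\gamma w)$.

Next, $\fl$ is stable under $\Ad_{(m,\bar m)}$, so it contains
$(p,\tilde p)=(\Ad_mR_0h,\Ad_{\bar m}(R_0-1)h)$ for $h\in\fh$. Put
$h'=\pi_0(\eta+a)$, so that $\pi_0(y+q)=R_0h'$. As $(q,p)=0$, we find
\[
(y,p)-(y-\xi,\tilde p)=(y+q,p-\tilde p)+(q+\xi,\tilde p)
=(R_0h',h)+(h',(R_0-1)h)=0.
\]

Equation (\ref{orth}) also holds with $R\xi$ in place of $y$, since $\fl$ is
isotropic. The differences $p-\tilde p$ from the two families span $\fb_+$.
Hence $\epsilon$ is orthogonal to $\fb_+$; that is, $\epsilon\in\fn_+$.

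Let $Q_m=\Ad_m\pi_+\Ad_m^{-1}$, the projection onto $\fn_+$ along $\Ad_m\fb_-$.
The stability of $\fl$ shows that $\gamma Q_ml_1=Q_{\bar m}l_2$ for
$(l_1,l_2)\in\fl$. Now take $w=(\partial_um)m^{-1}$. From
$(\partial_un)n^{-1}=u-\Ad_n\pi_0u$ and $\gamma w=\Ad_{\bar m}z(u)$, we get
\[
y-w=\Ad_m\pi_0u-q\in\Ad_m\fb_-,\qquad
y-\xi-\gamma w=\Ad_{\bar m}(S-1)(\eta+a)\in\Ad_{\bar m}\fb_-.
\]
So $\gamma Q_my=Q_{\bar m}(y-\xi)$. Subtracting the same relation for $R\xi$
leaves $\gamma\epsilon=\epsilon$. As $\gamma$ is nilpotent, $\epsilon=0$.
\end{proof}

We now treat both sides together. The Weyl group element $c$ in the following
construction will be the identity until the last section. Set
\[
\Omega_c=B_+w_0B_+\cap\dot cB_-w_0B_-,\qquad V_c=U_+\cap\dot cU_-\dot c^{-1}.
\]
For $g\in\Omega_c$, define $n,m$ as before, and define $n',m'\in U_-$ by
$g\in\dot cB_-\dot w_0n'$ and $m'\delta(m')^{-1}=n'$. The formula
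\[
\Psi_c(g)=\gamma(m)\,g\,\delta(m')
\]
defines an $\ch$-equivariant morphism $\Omega_c\to G$. We write $\Psi=\Psi_1$
and $\Omega=\Omega_1=G^{w_0,w_0}$.

\begin{proposition}\label{poisson}
Let $f_1,f_2$ be regular functions on an open subset of $G$, and suppose that
the functions $\tilde f_i=f_i\circ\Psi_c$ are left $V_c$-invariant. Then
$\{f_1,f_2\}\circ\Psi_c=\{\tilde f_1,\tilde f_2\}_{\rm st}$. In particular,
$\Psi$ is a Poisson map.
\end{proposition}

\begin{proof}
Let $\xi_i=\nabla f_i(\Psi_c(g))$. By the chain rule,
$\nabla\tilde f_i=\eta_i+a_i+b_i$, where $\eta_i,a_i$ are as in the lemma and
$b_i$ comes from differentiating $\delta(m')$. As $m'$ depends only on
$B_-\dot c^{-1}g$, we have $b_i\in\Ad_{\dot c}\fn_-$. Thus
$Sb_i\in\fv=\Lie V_c$. Both $\nabla\tilde f_j$ and $b_j$ are orthogonal to
$\fv$. Using $S^*=1-S$, we obtain
\[
(S\nabla\tilde f_1,\nabla\tilde f_2)
=(S(\eta_1+a_1),\eta_2+a_2)+(\eta_1+a_1,b_2).
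\]
Let $\eta_i',a_i',b_i'$ be the images of $\eta_i,a_i,b_i$ under $\Ad_g^{-1}$.
Since $a_i'\in\fn_+$,
\[
(S'\nabla'\tilde f_1,\nabla'\tilde f_2)
=(S'(\eta_1'+b_1'),\eta_2'+b_2')+(a_1,\eta_2+b_2).
\]
On subtraction the terms $(a_1,b_2)$ cancel, leaving
\[
\big[(S(\eta_1+a_1),\eta_2+a_2)-(a_1,\eta_2)\big]
-\big[(S'(\eta_1'+b_1'),\eta_2'+b_2')-(\eta_1',b_2')\big].
\]
The first expression is $(R\nabla f_1,\nabla f_2)$, by the lemma. Let $\tau$ be
the anti-automorphism that fixes $\fh$ and interchanges $e_{\pm\alpha}$ for
$\alpha\in\Pi$. Then $\tau(R')^*\tau$ is the operator attached to the triple
$\delta$ and to $1-R_0'$. Apply the lemma to this operator at the point
$\tau(\dot c^{-1}g)$, with the subscripts interchanged. It shows that the second
expression is $(R'\nabla'f_1,\nabla'f_2)$.
\end{proof}

\begin{definition}
Let $\phi$ be the partially defined injection of $\Pi$ given by
$\phi(\alpha)=\big(\delta((\gamma\alpha)^*)\big)^*$, and let $J$ be its set of
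periodic points. Following \cite{gsv3}, we call the pair $(\gamma,\gamma')$
{\em aperiodic} if $J$ is empty, and {\em periodic} otherwise.
\end{definition}

For $X\in G$ and any $(m,m')\in U_+\times U_-$, define $p_1,p_2\in G$ by
\begin{equation}\label{frame}
X=m\,p_1\dot w_0\,\delta(m')=\gamma(m)\,p_2\dot w_0\,m'.
\end{equation}
Call $(m,m')$ a {\em frame} for $X$ if $p_1\in P_J$ and $p_2\in P_{\gamma J}$.
With $g=\gamma(m)^{-1}X\delta(m')^{-1}$, $n=\gamma(m)^{-1}m$ and
$n'=m'\delta(m')^{-1}$, we have
\begin{equation}\label{pg}
p_1\dot w_0=n^{-1}g,\qquad p_2\dot w_0=g(n')^{-1}.
\end{equation}
So the preimages of $X$ under $\Psi_c$ correspond to the pairs $(m,m')$ with
$p_1\in B_-$ and $p_2\in\dot cB_-$.

\begin{lemma}\label{frames}
If $(m,m')$ and $(mu,u'm')$ are frames for $X$, then the supports of $u$ and
$u'$ lie in $J$ and $(\gamma J)^*$, respectively.
\end{lemma}

\begin{proof}
Let $\tilde p_1,\tilde p_2$ belong to the second frame. By (\ref{frame}),
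\begin{equation}\label{change}
u=p_1\big(\dot w_0\delta(u')^{-1}\dot w_0^{-1}\big)\tilde p_1^{-1},\qquad
\dot w_0u'\dot w_0^{-1}=\tilde p_2^{-1}\gamma(u)^{-1}p_2.
\end{equation}
An element of $U_+$ lies in $P_I$ exactly when its support lies in $I$. Thus the
supports $I,I'$ of $u,u'$ satisfy $I\subseteq J\cup(\delta I')^*$ and
$(I')^*\subseteq\gamma J\cup\gamma I$. It follows that
$I\setminus J\subseteq\phi(I\setminus J)$. A finite set contained in its own
image under $\phi$ consists of periodic points. Hence $I\subseteq J$, and then
$(I')^*\subseteq\gamma J$.
\end{proof}

\section{Aperiodic pairs}

For $g\in\Omega$, let $t_1,t_2\in H$ be the torus components of $p_1,p_2$, so
that $g\in U_+t_1\dot w_0U_+\cap U_-t_2\dot w_0U_-$. The values of the
fundamental weights on $t_1$ and $t_2$ are the generalised minors defining the
$2\ell$ components of $G\setminus\Omega$; see \cite{fz}. By Lemma~\ref{nagata},
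the units of $\co(\Omega)$ are therefore represented, uniquely up to scalars, by
the functions $\nu(t_1)/\nu'(t_2)$ with $\nu,\nu'$ weights. We extend $\gamma$
and $\phi$ linearly to the spans of their domains.

\begin{lemma}\label{casimirs}
For any pair of triples, $\nu(t_1)/\nu'(t_2)$ is an $\ch$-invariant Casimir of
$\{-,-\}_{\rm st}$ if and only if $\phi\nu=\nu$ and $\nu'=\gamma\nu$.
\end{lemma}

\begin{proof}
The two gradients of $\log\nu(t_1)$ lie in $\nu+\fn_+$ and $-\nu^*+\fn_+$. Those
of $\log\nu'(t_2)$ lie in $\nu'+\fn_-$ and $-(\nu')^*+\fn_-$. The bracket is
unchanged if $S,S'$ are replaced by $S-1,S'-1$, and we use this form for the
first function. The Hamiltonian vector field of $\log(\nu(t_1)/\nu'(t_2))$ is
then seen to be $g\mapsto xg+gx'$, where
\[
x=R_0(\nu-\nu')-\nu,\qquad x'=R_0'(\nu^*-(\nu')^*)-\nu^*.
\]
It vanishes exactly when $x=x'=0$. Invariance under $H_\gamma$ means that
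$\nu-\nu'=\mu-\gamma\mu$ for some $\mu$ in the span of $\Gamma_1$. In that case
$x=\mu-\nu$, by (\ref{cartan}). So the two conditions on the left amount to
$\nu'=\gamma\nu$. In the same way, those on the right amount to
$(\nu')^*=\gamma'(\nu^*)$.
\end{proof}

\begin{proposition}\label{open}
If the pair is aperiodic, then $\Psi$ is an open immersion, $\co(G)$ with the
bracket {\rm(\ref{bracket})} satisfies Hypothesis~\ref{hyp}, and $K=\mc$.
\end{proposition}

\begin{proof}
By Lemma~\ref{frames}, $\Psi$ is injective. An injective morphism between smooth
irreducible complex varieties of the same dimension is an open immersion. By
Proposition~\ref{poisson}, $\Psi$ takes an $H\times H$-stable chart of $\Omega$
to a chart of $G$. Let $a\in\Lambda_0$. The zeros and poles of $x^a$ in $\Omega$
are $H\times H$-stable Poisson hypersurfaces, and $\Omega$ has none of these.
Thus $x^a$ is a unit on $\Omega$. If $\phi\nu=\nu$, then the simple roots
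occurring in $\nu$ are periodic, so $\nu=0$. Lemma~\ref{casimirs} now gives
$a=0$.
\end{proof}

To count the frozen variables, we need to know which translations of $\Omega$
extend to $G$ through $\Psi$.

\begin{lemma}\label{extend}
Suppose that the pair is aperiodic. Let $x,x'\in\fh$, and assume that $\Psi$
takes the vector field $g\mapsto xg+gx'$ to one which is regular on all of $G$.
Then $(x,x')\in\Lie\ch$.
\end{lemma}

\begin{proof}
Left translation by $H$ fixes $m'$, and right translation fixes $m$. Put
$w=(\partial_xm)m^{-1}$. Differentiating $n=\bar m^{-1}m$ gives
$w-\gamma w=\Ad_{\bar m}x-\Ad_mx$. Hence the value of the image field at
$X=\Psi(g)$ is $(x+p)X+Xp'$, where $p'\in\fg$ depends only on $m'$, and
$p=w+\Ad_mx-x\in\fn_+$ satisfies
\[
(1-\gamma)p=\Ad_{\bar m}x-x-\gamma(\Ad_mx-x).
\]
Fix $\beta\in\Gamma_1$. The coefficient of $e_{\gamma\beta}$ on the right is
$(\beta-\gamma\beta,x)\chi(m)$, where $\chi(m)$ is the coefficient of $e_\beta$
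in $\log m$. It is enough to find points of $\Psi(\Omega)$ which converge in
$G$, with $m'$ constant and $\chi(m)\to\infty$. This gives $x\in\fh_\gamma$, and
the statement for $x'$ follows on applying $\tau$.

The conditions $p_1,p_2\in B_-$ in (\ref{frame}) say that $\Ad_X$ takes the pair
of Borel subalgebras $(\Ad_{\delta(m')}^{-1}\fb_+,\Ad_{m'}^{-1}\fb_+)$ to the
pair $(\Ad_m\fb_-,\Ad_{\gamma(m)}\fb_-)$. Choose $m'$ with $n'\in B_+w_0B_+$, so
that the first pair is opposite. Take $m=m_0\exp(te_\beta)$ and let
$t\to\infty$. The second pair converges, and its limit is opposite provided that
\[
\gamma(m_0)^{-1}m_0\,\dot s_\beta\in\dot s_{\gamma\beta}B_-w_0B_-.
\]
The element $\gamma(m_0)^{-1}m_0$ ranges over all of $U_+$. Since
$\gamma\beta\neq\beta$, we have $s_{\gamma\beta}w_0\geq s_\beta$ in the Bruhat
order. Thus the open set on the right meets the closure of
$U_+\dot s_\beta B_-$, and a suitable $m_0$ exists. The opposite pairs form a
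single $G$-orbit, so $X$ can be chosen, for large $t$, to converge in $G$.
\end{proof}

\begin{theorem}\label{aperiodic}
For every aperiodic pair, $\co(G)$ has a cluster structure satisfying
{\rm (i)--(iv)}.
\end{theorem}

\begin{proof}
Proposition~\ref{open} and Theorem~\ref{cluster} give a structure of full rank
satisfying (ii) and (iv). Let $\mathfrak{t}$ be the space of toric derivations
that kill every $y_k$. Its dimension is the number of frozen variables, and it
contains $\Lie\ch$. We must show that $\mathfrak{t}=\Lie\ch$.

Identify $\Omega$ with $\Psi(\Omega)$. The group $\co(\Omega)^\times/\mc^*$ has
rank $2\ell$. By Lemma~\ref{nagata}, exactly $N-2\ell$ of the hypersurfaces
$x_k=0$ meet $\Omega$. The action of $H\times H$ on $\Omega$ preserves the chart,
and hence each of these hypersurfaces. They are therefore not Poisson, and the
corresponding indices are mutable. For such an index, $H\times H$ preserves the
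ideal $x_k\co_k\cap E_k=(1+y_k)E_k$, and so fixes $y_k$.

The toric derivations killing these $N-2\ell$ independent monomials form a space
of dimension $2\ell$, which must be $\fh\oplus\fh$. Thus
$\mathfrak{t}\subseteq\fh\oplus\fh$. Each element of $\mathfrak{t}$ preserves the
upper cluster algebra $\co(G)$, so it lies in $\Lie\ch$ by Lemma~\ref{extend}.
\end{proof}

\section{Periodic pairs}

For a periodic pair, Lemma~\ref{casimirs} provides invariant Casimirs on
$\Omega$. We show that they give rise to invariant Casimirs on $G$.

\begin{lemma}\label{dominant}
For every pair of triples, $\Psi$ is dominant and generically finite.
\end{lemma}

\begin{proof}
Take a tangent vector killed by $d\Psi$, and let $\mu\in\fn_+$ and
$\mu'\in\fn_-$ be the values on it of $m^{-1}dm$ and $dm'\,(m')^{-1}$.
Differentiating (\ref{frame}) gives
\[
\mu=-\pi_+\Ad_{p_1\dot w_0}\delta\mu',\qquad
\mu'=-\pi_-\Ad_{p_2\dot w_0}^{-1}\gamma\mu.
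\]
So $\mu=\Theta\mu$, where
$\Theta=\pi_+\Ad_{p_1\dot w_0}\delta\,\pi_-\Ad_{p_2\dot w_0}^{-1}\gamma$. As
$p_1,p_2\in B_-$, this operator does not increase the height of roots. Its
height preserving part sends $e_\alpha$ to a constant multiple of
\begin{equation}\label{leading}
\frac{(\phi\alpha)(t_1)}{(\gamma\alpha)(t_2)}\,e_{\phi\alpha},
\end{equation}
or to zero if $\phi\alpha$ is undefined. Hence $\det(1-\Theta)$ is a product,
over the cycles of $\phi$ on positive roots, of factors $1-\lambda$ with
$\lambda$ a nonconstant unit of $\co(\Omega)$. At a general point this
determinant is nonzero, so $\mu=\mu'=0$. The tangent vector is then zero, since
$g=\gamma(m)^{-1}X\delta(m')^{-1}$.
\end{proof}

\begin{theorem}\label{main}
Let $(\gamma,\gamma')$ be a pair of Belavin--Drinfeld triples for $G$. The
following conditions are equivalent.

{\rm (a)} $\co(G)$ has a cluster structure satisfying {\rm (i)--(iv)}.

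{\rm (b)} Every $\ch$-invariant rational Casimir of {\rm(\ref{bracket})} is
constant.

{\rm (c)} The pair is aperiodic.
\end{theorem}

\begin{proof}
Theorem~\ref{aperiodic} shows that (c) implies (a).

Assume (a), and fix a seed with variables $x_i$ and exchange ratios $y_k$. By
compatibility, $\{x_i,y_k\}$ is nonzero exactly when $i=k$. By (iii), $\Lie\ch$
consists of all toric derivations that kill the $y_k$. So $\Lie\ch$ and the
derivations $x_k^{-1}\{x_k,-\}$ span all toric derivations. This proves (b).

Finally, suppose that $J$ is not empty, and let $\nu$ be the sum of its
elements. By Lemma~\ref{casimirs}, $\lambda=\nu(t_1)/(\gamma\nu)(t_2)$ is a
nonconstant invariant Casimir on $\Omega$. By Lemma~\ref{dominant}, it is
algebraic over the Poisson subfield $\Psi^*\mc(G)$. The Hamiltonian derivations
of this subfield, and the elements of $\Lie\ch$, preserve the subfield and kill
$\lambda$. They therefore kill the coefficients of the minimal polynomial of
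$\lambda$. Some coefficient is nonconstant, so (b) fails.
\end{proof}

\begin{remark}\label{connected}
The proof that (a) implies (b) uses our convention that no $y_k$ is a Casimir.
If the quiver on the mutable indices is connected, this follows from (i), (iii)
and log-canonicity. Indeed, (\ref{skew}) still holds, so if one $d_k$ is zero
then all are. Every Hamiltonian vector field is then tangent to the
$\ch$-orbits. By Lemma~\ref{dominant} the same is true on $\Omega$, which would
make $\Omega$ a single $H\times H$-orbit. This is impossible, as
$\dim G>2\ell$.
\end{remark}

\begin{corollary}\label{lie}
The conjecture of \cite{gsv1} holds for a triple $\gamma$ if and only if there
is no nonempty $I\subseteq\Gamma_1$ such that both $I$ and $\gamma I$ are stable
under $-w_0$. In particular, it fails for every nontrivial triple in types $B$,
$C$, $D_{2n}$, $E_7$, $E_8$ and $F_4$.
\end{corollary}

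\begin{proof}
Here $\delta=\gamma^{-1}$. Any such $I$ is permuted by $\phi$. Conversely,
$\phi^{-1}(\alpha)=\phi(\alpha^*)^*$, so $J^*=J$, and then
$(\gamma J)^*=\gamma J$. In the types listed, $w_0=-1$.
\end{proof}

For example, with Bourbaki's numbering, the conjecture holds for
$\alpha_1\mapsto\alpha_3$ in type $E_6$, and for $\alpha_1\mapsto\alpha_{2n+1}$
in type $D_{2n+1}$. In every type, Theorem~\ref{aperiodic} applies to all pairs
in which one of the triples is trivial.

\section{Orientable pairs have log-canonical charts}

The connected components of $\Gamma_1$ are of type $A$, since $\gamma$ would fix
a branch point or a multiple edge of $\Gamma_1$. The same is therefore true of
$J$.

\begin{definition}
A pair of triples is {\em orientable} if each power of $\phi$ that maps a
component of $J$ to itself fixes that component pointwise.
\end{definition}

A pair $(\gamma,\gamma)$ is always orientable outside types $A$ and $D_{2n+1}$.
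If $w_0=-1$, then $\phi$ is the identity on $\Gamma_1$. In type $E_6$, a nonempty
$J$ and its image $\gamma J$ are distinct isomorphic subdiagrams stable under
$-w_0$, and inspection shows that such subdiagrams have no edges.

Assume from now on that the pair is orientable. We use a monodromy in a Levi
subgroup, of the kind that governs the symplectic leaves in \cite{y}, and put it
in normal form by means of a cyclic vector, as is done in the examples of
\cite{gsv4}.

From each orbit of $\gamma\phi\gamma^{-1}$ on the components of $\gamma J$,
select one component $C$. Number its roots $\alpha_1,\dots,\alpha_{k-1}$ in
order, where $k$ depends on $C$, and put $c_C=s_1s_2\cdots s_{k-1}$. Let $c$ be
the product of the $c_C$. Then $V_c$ is the product, over the selected
components, of the groups of upper unitriangular $k\times k$ matrices whose
off-diagonal entries lie in the first row. Put $Y=G^{w_0,cw_0}$. The
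factorisation $\dot cU_-\dot c^{-1}=V_c\,(U_-\cap\dot cU_-\dot c^{-1})$ shows
that multiplication is an isomorphism $V_c\times Y\to\Omega_c$.

\begin{lemma}\label{openc}
The map $\Psi_c$ is an open immersion. The resulting projection
$\Psi_c(\Omega_c)\to Y$ is a Poisson map from {\rm(\ref{bracket})} to
$\{-,-\}_{\rm st}$.
\end{lemma}

\begin{proof}
Two preimages of a point give frames $(m,m')$ and $(mu,u'm')$. The support $I$
of $u$ lies in $J$, by Lemma~\ref{frames}. Let $\sigma$ be the partial map on
$\gamma J$ that sends $\alpha_{i+1}$ to $\alpha_i$ in each selected component,
is undefined at $\alpha_1$, and fixes the other components. Since
$c^{-1}\alpha_{i+1}=\alpha_i$ and $c^{-1}\alpha_1<0$, we have
$\dot c^{-1}\gamma(u)\dot c\in P_{\sigma\gamma I}$. By (\ref{change}), the
support $I'$ of $u'$ satisfies $(I')^*\subseteq\sigma\gamma I$ and
$I\subseteq(\delta I')^*$. Thus $I$ is contained in its image under
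$\phi\gamma^{-1}\sigma\gamma$. By orientability, each passage of this map round
an orbit of components lowers the index of a root by one. It has no periodic
points, so $I$ and $I'$ are empty. Hence $\Psi_c$ is injective, and so is an
open immersion.

The standard cobracket of a positive root vector $e_\alpha$ is a sum of an
element of $\fh\wedge e_\alpha$ and multiples of $e_\beta\wedge e_{\beta'}$,
with $\beta,\beta'$ positive and $\beta+\beta'=\alpha$. If $c^{-1}\alpha<0$,
then $c^{-1}\beta<0$ or $c^{-1}\beta'<0$. So the cobracket takes $\fv$ into
$\fv\wedge\fg$, and the left $V_c$-invariant functions are closed under
$\{-,-\}_{\rm st}$. Their brackets may be computed on the Poisson subvariety
$Y$. The second statement now follows from Proposition~\ref{poisson}.
\end{proof}

Given a frame for $X$, let $l_1,l_2$ be the Levi components of $p_1\in P_J$ and
$p_2\in P_{\gamma J}$, and set
\[
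M=\gamma\circ\Ad_{l_1\dot w_0}\circ\,\delta\circ\Ad_{l_2\dot w_0}^{-1}
\in{\rm Aut}(\fs_{\gamma J}).
\]
Its outer class is given by $\gamma\phi\gamma^{-1}$. Let $r$ be the length of
the orbit of a selected component $C$. By orientability, $M^r$ restricts to an
inner automorphism of $\fs_C$, which we regard as an element $M_C\in PGL_k$.

\begin{lemma}\label{class}
Each regular class function of $M_C$, viewed as a function on
$\Psi_c(\Omega_c)$, is an $\ch$-invariant Casimir.
\end{lemma}

\begin{proof}
By Lemma~\ref{frames} and (\ref{change}), a change of frame conjugates $M$ by
$\Ad_{\gamma(u)}$. By Lemma~\ref{dominant}, we may therefore compute the
function at a general point from the frame given by a preimage under $\Psi$. For
this frame $M_C$ is lower triangular. As in (\ref{leading}), the ratios of its
consecutive diagonal entries are constant multiples of functions
$\nu(t_1)/(\gamma\nu)(t_2)$, with $\nu$ the sum of a $\phi$-orbit in $J$. These
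are invariant Casimirs, by Lemma~\ref{casimirs}. The result follows because
$\Psi$ is dominant, equivariant and Poisson.
\end{proof}

\begin{theorem}\label{orientable}
For every orientable pair, $\co(G)$ with the bracket {\rm(\ref{bracket})}
satisfies Hypothesis~\ref{hyp}. Consequently, it has log-canonical coordinates
$x_1,\dots,x_{\dim G}$ consisting of prime elements, with exchange relations
$x_kx_k'=F_k(y_k)$ whose coefficients are invariant Casimirs, and
\[
\co(G)[\mathcal{S}^{-1}]=KL\cap\bigcap_{k\ \rm mutable}E_k[(x_k')^{\pm1}].
\]
\end{theorem}

\begin{proof}
Identify $\Omega_c$ with its image, and use the frame given by $\Psi_c$. As
$p_1\in B_-$ and $p_2\in\dot cB_-$, the element $M_C$ has a unique
representative $T=bc_C^{-1}\in GL_k$, where $c_C$ is read as a permutation
matrix and $b$ is lower triangular with $b_{11}=1$. The entries $b_{ii}$ are
units on $V_c\times Y$, and hence are units of $\co(Y)$. We have
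$T_{i,i+1}=b_{ii}$ and $T_{ij}=0$ for $j>i+1$. The first column of $T$ is zero,
except for $T_{k1}=b_{kk}$.

By (\ref{pg}), replacing $g$ by $vg$, with $v\in V_c$, fixes $p_1$ and replaces
$p_2$ by $vp_2$. So $T$ becomes $Tv_C^{-1}$, where $v_C$ is the factor of $v$
belonging to $C$. If the first row of $v_C^{-1}$ is $(1,a_2,\dots,a_k)$, the
effect is to add $b_{kk}a_j$ to $T_{kj}$ for $j\geq2$. In the matrix $t-T$, the
cofactor of the $(k,j)$ entry has degree $j-1$ in $t$, and its leading
coefficient is $\pm b_{jj}\cdots b_{k-1,k-1}$. Let $z_{C,j}$ be the coefficient
of $t^j$ in $\det(t-T)$, for $1\leq j\leq k-1$. These functions are obtained
from $a_2,\dots,a_k$ by an affine substitution over $\co(Y)$, whose matrix is
triangular with units on the diagonal. Thus $\co(\Omega_c)$ is the polynomial
ring over $\co(Y)$ in all the $z_{C,j}$.

Choose a chart of $Y$. Its coordinates are log-canonical for (\ref{bracket}), by
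Lemma~\ref{openc}, and the unit $\det T$ is a scalar multiple of a monomial in
them. By Lemma~\ref{class}, $z_{C,j}^k/(\det T)^{k-j}$ is an invariant Casimir.
Hence the $z_{C,j}$ are $\ch$-eigenvectors, and they are log-canonical, with
rational coefficients, with each other and with the coordinates of $Y$.
Inverting them gives a chart of $G$. The remaining statements follow from
Lemma~\ref{nagata}, Proposition~\ref{key} and Theorem~\ref{general}.
\end{proof}

This theorem does not prove the amended conjecture in full. We have not shown
that the coefficients of the $F_k$ are monomials in the frozen variables, nor
removed the localisation at $\mathcal{S}$, and we make no claim about
generalised structures for pairs that are not orientable.

\end{document}
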